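\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\renewcommand{\d}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\A}{\mathcal A}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\capa}{{\rm cap}}

\begin{document}
\title[First order self-trapping transitions]{First order self-trapping transitions for the Polaron in an ideal Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{82B26, 60K35, 60F10, 81V70}
\keywords{Polaron problem, self-trapping, Pekar functional, moving traps, parabolic Anderson model}

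\begin{abstract}
A particle in an ideal Bose gas of density $\nu$ is described by the Polaron measure
$$
\d\widehat\P_T=Z_T^{-1}\exp\Big\{-\nu\int\d y\,\mathbf E_y\Big[1-\e^{-\int_0^TV(Y_t-X_t)\d t}\Big]\Big\}\,\d\P ,
$$
which is also the annealed law of a path $X$ among moving traps or catalysts $Y$. Mean-field theory predicts that a polaron can become self-trapped abruptly. For optical phonons this prediction is known to fail at every finite coupling. We prove that it is correct for the Bose gas in three dimensions.

On $\Z^3$, with an attractive contact interaction close to the binding threshold and for every mass ratio, the ground state energy is not differentiable at a critical density. There the jump rate of the particle falls from almost its free value to almost zero. For a light particle, on $\Z^3$ or on $\R^3$, every first order transition between separated minimizers of the Pekar functional persists at finite parameters. As a consequence, the survival exponent of a random walk among moving traps on $\Z^3$ can have arbitrarily many corners. On $\Z^d$ with $d\ge5$ it has none.
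\end{abstract}
\maketitle

\section{Introduction and motivation}

A particle that deforms the surrounding medium may be caught in its own deformation. Landau \cite{L33} proposed this mechanism, called \emph{self-trapping}, for an electron in a polar crystal, and the polaron problem grew out of it. When the medium is integrated out, one is left with a self-attractive measure on paths. For the Fr\"ohlich model it has the density
\begin{equation}\label{frohlich}
\frac1{Z_{\eps,T}}\exp\bigg\{\frac12\int_{-T}^T\int_{-T}^T\frac{\eps\e^{-\eps|t-s|}}{|X_t-X_s|}\,\d s\,\d t\bigg\}
\end{equation}
with respect to Brownian increments. Donsker and Varadhan \cite{DV83} proved that its free energy converges, as $\eps\to0$, to Pekar's mean-field variational formula. Mukherjee and Varadhan \cite{MV18} showed that the measure itself converges to the increments of the Pekar process. The effective mass has since been shown to follow the mean-field prediction as well \cite{BMSV,B26}.

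All these statements are asymptotic. Mean-field theory also makes a qualitative prediction. For many couplings the analogue of Pekar's functional has two competing minimizers, a wide one and a narrow one, which exchange their roles at a critical parameter \cite{T61,EH76}. Self-trapping should then be a first order phase transition. Whether this can happen before any limit is taken is a classical question, and it is the title question of the review by Gerlach and L\"owen \cite{GL91}. For optical phonons the answer is negative \cite{Sp87,Lo88,GL91}, see also \cite{LMM}. The ground state energy is an isolated simple eigenvalue, so it is analytic, and the predicted transition is only a crossover. The transitions that we know of in related models have other origins: an external pinning potential \cite{Sp86}, the symmetry of a two-level system \cite{Sp89,BHKP}, or, numerically, a change of the ground state momentum under couplings that destroy positivity \cite{M10}.

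In the present article we show that the transition does occur for another standard polaron, an impurity in an ideal Bose--Einstein condensate. Let $X$ have generator $\kappa\Delta$ and law $\P$, and let $Y$ have generator $\Delta$. Thus $\kappa$ is the mass of a boson divided by the mass of the impurity. For a pair potential $V$ and a density $\nu$, the Feynman--Kac formula leads to the \emph{Polaron measure}
\begin{equation}\label{polaron}
\d\widehat\P_T=\frac1{Z_T}\,\e^{-\nu\A_T(X)}\,\d\P,\qquad
\A_T(X)=\int\d y\,\mathbf E_y\Big[1-\e^{-\int_0^TV(Y_t-X_t)\,\d t}\Big].
\end{equation}
It depends only on the increments of $X$. To second order in $V$ it is a pair interaction like \eqref{frohlich}, whose kernel integrates in time to a smeared Coulomb potential. Self-trapping of such impurities has been studied in mean-field theory, for instance in \cite{CT06}, and we refer to \cite{G21} for the special features of the ideal gas.

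The measure \eqref{polaron} is also familiar in probability. For $V\ge0$ it is the annealed law of a path that survives among a Poisson system of moving traps \cite{DGRS,ADS}. For $V\le0$, $Z_T$ is the first moment of the parabolic Anderson model with moving catalysts. G\"artner and den Hollander \cite{GH06} studied the exponential growth rate of this moment on $\Z^d$. They found when it is finite, proved continuity, monotonicity and convexity in $\kappa$, and discovered Pekar's formula in its asymptotics for $d=3$. To our knowledge, no point of non-differentiability of this rate was known in any of these settings.

Here is the reason for the transition. The impurity deforms the condensate by an amount that decays like $q/|y|$, and the \emph{charge} $q$ is different in the wide and in the narrow state. Passing from one state to the other therefore requires rebuilding an infinitely extended cloud. In the path measure, the charges at times $s$ and $t$ interact through the return probability $|t-s|^{-3/2}$, and this decay is slow enough for a one-dimensional system to order \cite{D69}. In \eqref{frohlich} the charge is fixed and the memory decays exponentially.

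We will not use the analogy with Ising chains in the proof. Instead we switch on the long waves of the condensate one dyadic shell at a time. Each shell acts on the energy, viewed as a function of the condensate amplitude, by a Hopf--Lax transform, up to a small error. The transform turns a rounded corner into a true one, the error rounds it again, and in three dimensions the total loss is finite. The estimate for one shell uses localization and coherent states in the manner of Lieb and Thomas \cite{LT97}. Treating an infrared problem shell by shell is a standard idea, see \cite{BFS}, and so is viewing a first order transition as a shock of a Hamilton--Jacobi equation \cite{BZ83}. For spin systems, the persistence of mean-field transitions was proved by different means in \cite{BC03}.

\section{Main results: Self-trapping as a phase transition}

\subsection{Notation.}
Let $\X$ be $\Z^3$ or $\R^3$. On $\Z^3$, integrals over space are sums, and $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$. We write $K(\phi)=\langle\phi,-\Delta\phi\rangle$, also for functions with values in a Hilbert space. The symbol of $-\Delta$ is $\omega(k)$, and $\d k$ includes the factor $(2\pi)^{-3}$. On $\Z^3$ we set
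$$
G(x)=\int\frac{\e^{ikx}}{\omega(k)}\,\d k,\qquad G=G(0),
$$
and we denote by $N_T$ the number of jumps of $X$ in $[0,T]$. Under $\P$ we have $N_T/T\to6\kappa$.

The potential $V$ is real, satisfies $|V|\le A$, and vanishes for $|y|>A$. We assume that it is \emph{stable with margin} $\tau\in(0,1]$, which means that its negative part obeys
\begin{equation}\label{stable}
\int V_-|\phi|^2\le(1-\tau)K(\phi)\qquad\text{for all }\phi\in H^1(\X).
\end{equation}
Every $V\geq0$ is stable. On $\Z^3$, the potential $V=\gamma\1_{\{0\}}$ with $-1/G<\gamma<0$ is stable with margin $1+\gamma G$. The value $\gamma=-1/G$ is the threshold at which a static impurity binds a boson.

The \emph{ground state energy}
$$
E(\kappa,\nu)=-\lim_{T\to\infty}\frac1T\log Z_T
$$
exists by Lemma \ref{lem-FK} below, and it is concave in $\nu$. We write $\partial^\pm$ for one-sided derivatives, taken in $\nu$ when applied to $E$. A \emph{corner} is a point where the two differ. An event is \emph{typical} if its $\widehat\P_T$-probability tends to one as $T\to\infty$. By the exponential Chebyshev inequality, for every $\delta>0$ it is typical that
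\begin{equation}\label{typical}
\partial^+E(\kappa,\nu)-\delta\le\A_T/T\le\partial^-E(\kappa,\nu)+\delta .
\end{equation}

The \emph{Pekar functional} of the model is $K+\lambda Q$, where
\begin{equation}\label{pekar}
\begin{aligned}
Q(\psi)&=\inf_{\phi\in H^1}\Big\{K(\phi)+\int(V*\psi^2)\,|1+\phi|^2\Big\},\\
\Ecal(\lambda)&=\inf_\psi\big\{K(\psi)+\lambda Q(\psi)\big\}.
\end{aligned}
\end{equation}
Here and below $\psi\in H^1(\X)$ is real with $\|\psi\|_2=1$. The number $Q(\psi)$ is the charge of the state $\psi$. We call $\lambda_*>0$ a \emph{separated corner with levels} $q_1<q_2$ if
\begin{equation}\label{separated}
\begin{gathered}
\partial^+\Ecal(\lambda_*)<q_1<q_2<\partial^-\Ecal(\lambda_*),\\
\inf\big\{K(\psi)+\lambda_*Q(\psi):q_1\le Q(\psi)\le q_2\big\}>\Ecal(\lambda_*).
\end{gathered}
\end{equation}
Thus two branches of minimizers cross at $\lambda_*$, and some range of intermediate charges costs more.

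\subsection{Main results.}
Our first result holds for every mass ratio.

\begin{theorem}[Self-trapping near the binding threshold]\label{thm1}
Let $\X=\Z^3$ and $V=-\frac{1-\tau}{G}\1_{\{0\}}$. For every $\kappa>0$ and $\delta\in(0,1)$ there is $\tau_0>0$ with the following property. If $0<\tau<\tau_0$, then $\nu\mapsto E(\kappa,\nu)$ has a corner at a point $\nu_c$ with
$$
\Big|\frac{\nu_c}{6\kappa G\tau}-1\Big|\le\delta .
$$
For all $\nu$ sufficiently close to $\nu_c$, it is typical that
$$
N_T\ge(6-\delta)\kappa T\quad\text{if }\nu<\nu_c,\qquad\qquad N_T\le\delta\kappa T\quad\text{if }\nu>\nu_c .
$$
\end{theorem}

In this theorem $\tau$ and $\kappa$ are fixed while $\nu$ crosses $\nu_c$. An arbitrarily small change of the density turns an almost free particle into an almost immobile one.

For a light particle, mean-field theory predicts the transitions of a general potential.

\begin{theorem}[Persistence of mean-field transitions]\label{thm2}
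Let $V$ be stable, on $\Z^3$ or on $\R^3$. Then $\kappa^{-1}E(\kappa,\kappa\lambda)\to\Ecal(\lambda)$ as $\kappa\to\infty$. Let $\lambda_*$ be a separated corner with levels $q_1<q_2$, and let $\delta>0$. Then for every sufficiently large $\kappa$ there is $\nu_c$ such that
$$
|\nu_c/\kappa-\lambda_*|\le\delta,\qquad\partial^-E(\kappa,\nu_c)\ge q_2-\delta,\qquad\partial^+E(\kappa,\nu_c)\le q_1+\delta .
$$
On $\Z^3$, the typical values of $N_T/T$ drop by at least $(\lambda_*(q_2-q_1)-\delta)\kappa$ when $\nu$ crosses $\nu_c$ from below.
\end{theorem}

\begin{cor}\label{cor}
{\rm(a)} Let $\X=\Z^3$ and $V=\gamma\1_{\{0\}}$. For every $n$ there is $\gamma_n$ such that, for each $\gamma\ge\gamma_n$ and all sufficiently large $\kappa$, the function $\nu\mapsto E(\kappa,\nu)$ has at least $n$ corners.

{\rm(b)} Let $\X=\R^3$ and let $V\ne0$ be stable with $\int V=0$. Then $\nu\mapsto E(\kappa,\nu)$ has a corner for all sufficiently large $\kappa$.
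\end{cor}

Part (a) concerns the usual random walk among moving traps. The walker keeps a bubble almost free of traps, and the shape of the bubble changes discontinuously with $\nu$. Part (b) shows that the lattice is not needed. The dimension, however, matters.

\begin{theorem}[No first order transition in high dimensions]\label{thm3}
Consider \eqref{polaron} on $\Z^d$ with $d\ge5$ and $V=\gamma\1_{\{0\}}$, where $\gamma>-1/G$ and $G$ is the Green function of $\Z^d$ at the origin. For every $\kappa>0$, the function $\nu\mapsto E(\kappa,\nu)$ is continuously differentiable on $(0,\infty)$.
\end{theorem}

\begin{remark}
The function $6\kappa-E$ is jointly convex in $(\log\kappa,\nu)$, and its subgradients in $\log\kappa$ bound the typical values of $N_T/T$. Hence in Theorem \ref{thm1} the curve $\kappa\mapsto E(\kappa,\nu_c)$ has a corner too. Up to normalization, this is the first Lyapunov exponent of \cite{GH06}.
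\end{remark}

\begin{remark}
Our construction of corners of $\Ecal$ for large $\gamma$ works on $\Z^d$ for every $d\ge3$. By Theorem \ref{thm3}, for $d\geq5$ they are artifacts of the approximation. We do not settle $d=4$, and we do not claim to have found all the transitions. The proofs use the quadratic dispersion of the ideal gas and do not cover interacting bosons.
\end{remark}

We proceed as follows. Section \ref{sec-review} recalls the Hamiltonian behind \eqref{polaron}. Section \ref{sec-corners} contains a criterion for the survival of a corner under repeated Hopf--Lax transforms, and Section \ref{sec-shell} shows that it applies to the energy. The theorems are proved in Section \ref{sec-proofs}.

\subsection{Review: The Hamiltonian.}\label{sec-review}
For $s\ge0$, consider the bosonic Fock space over the momenta $|k|>s$, with annihilation operators $a(k)$, and set
$$
a^s_y=\int_{|k|>s}\e^{iky}a(k)\,\d k,\qquad H_f=\int_{|k|>s}\omega(k)\,a(k)^*a(k)\,\d k .
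$$
States $\Psi$ are square integrable functions of $x\in\X$ with values in this space. For $b\in\mathbb C$ we define
\begin{equation}\label{ham}
H_s(b)=-\kappa\Delta_x+H_f+\int V(y-x)\,(a^s_y+b)^*(a^s_y+b)\,\d y
\end{equation}
as a quadratic form, and we put $E_s(b)=\inf{\rm spec}\,H_s(b)$. By \eqref{stable}, the negative part of the interaction has form bound less than one relative to $H_f$.

The chaos expansion identifies the Fock space for $s=0$ with $L^2$ of the Poisson process $\xi$ of intensity $\nu$ on $\X$. The vacuum becomes the constant function, $\e^{-tH_f}$ becomes the semigroup of independent particles with generator $\Delta$, and $\int f(y)(a^0_y+\sqrt\nu)^*(a^0_y+\sqrt\nu)\,\d y$ becomes multiplication by $\sum_{y\in\xi}f(y)$. See \cite{AKR,LP}. Therefore $H=H_0(\sqrt\nu)$ generates the Feynman--Kac semigroup of $X$ and the particles, with the potential $\sum_{y\in\xi}V(y-x)$. For the negative part of the potential this follows by truncation and monotone convergence. Averaging the Feynman--Kac weight over the particles gives $\e^{-\nu\A_T(X)}$.

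\begin{lemma}\label{lem-FK}
The limit $E(\kappa,\nu)$ exists and equals $E_0(\sqrt\nu)$.
\end{lemma}
\begin{proof}
If $\Psi(x,\xi)$ is bounded and vanishes for large $|x|$, then $\langle\Psi,\e^{-TH}\Psi\rangle\le C_\Psi Z_T$. Such functions are dense, so $\liminf T^{-1}\log Z_T\ge-E_0(\sqrt\nu)$.

For the converse we first bound $\A_T$. Let $V_t=V(\cdot-X_t)$, and let $w$ solve $\partial_tw=\Delta w+V_t(1-w)$ with $w(0)=0$. Then $\A_T=\int w(T)=\int_0^T\int V_t(1-w)$. By \eqref{stable} and Sobolev's inequality,
$$
\tfrac12\partial_t\|w\|_2^2\le-\tau K(w)+CK(w)^{1/2}.
$$
Hence $\int_0^TK(w)\,\d t\le CT$, and $|\A_T|\le CT$ for every path. It follows that the contribution of $\{|X_T-X_0|>T^2\}$ to $Z_T$ decays faster than any exponential. The rest is at most $C\langle\1_B,\e^{-TH}\1_{B'}\rangle\le CT^3\e^{-TE_0(\sqrt\nu)}$ for $T\geq1$, where $B$ and $B'$ are the balls of radii $1$ and $T^2+1$.
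\end{proof}

\section{Some results on corners of semiconcave functions}\label{sec-corners}

We begin with an elementary way of finding corners. Recall that if concave functions converge pointwise, then all limit points of their supergradients at a given point are supergradients of the limit.

\begin{lemma}\label{lem-jump}
Let $K\ge0$ and $Q$ be functions on some set, with $Q$ bounded, and let $\Ecal(\lambda)=\inf(K+\lambda Q)$. Let $I$ be an open interval and $q_1<q_2$. Suppose that
$$
\inf\{K+\lambda Q:q_1\le Q\le q_2\}>\Ecal(\lambda)\qquad\text{for all }\lambda\in I,
$$
and that on $I$ the function $\Ecal$ has a supergradient above $q_2$ and one below $q_1$. Then there is $\lambda_*\in I$ with $\partial^-\Ecal(\lambda_*)\ge q_2$ and $\partial^+\Ecal(\lambda_*)\le q_1$.
\end{lemma}
\begin{proof}
Along a minimizing sequence at $\lambda$, every limit point of $Q$ is a supergradient of $\Ecal$ at $\lambda$. So wherever $\Ecal'$ exists in $I$, it lies outside $(q_1,q_2)$. Since it is monotone, it must jump across this interval.
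\end{proof}

Fix $C_0\ge1$ and $M\geq1$. In the rest of this section $C$ depends only on these two numbers. Let $\mathcal C$ be the class of functions $f:\R\to\R$ such that $|f(\beta)|\le C_0\beta^2$ and $f(\beta)-C_0\beta^2$ is concave. Every $f\in\mathcal C$ satisfies
\begin{equation}\label{lip}
|f(\beta)-f(\beta')|\le C(|\beta|+|\beta'|)\,|\beta-\beta'| .
\end{equation}
For $g>0$ and $h>0$ we define the \emph{Hopf--Lax transform} and the difference quotients
$$
\Lcal_gf(\beta)=\inf_{z\in\R}\Big\{f(\beta+z)+\frac{z^2}g\Big\},\qquad D_h^\pm f(\beta)=\pm\frac{f(\beta\pm h)-f(\beta)}h .
$$
If $g\le1/C$ and $|\beta|\le M+1$, the infimum is attained. Comparing with $z=0$ and using \eqref{lip}, we see that every minimizer satisfies
\begin{equation}\label{small}
|z|\le C_1g,
\end{equation}
where $C_1$ depends only on $C_0$ and $M$.

The next lemma says that a corner which is visible at resolution $h\ll g$ becomes a true corner of $\Lcal_gf$.

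\begin{lemma}\label{lem-sharp}
Let $f\in\mathcal C$, $0<h\le g\le1/C$ and $|\beta_0|\le M+\frac12$. There is $\beta_1$ with $|\beta_1-\beta_0|\le C_1g$ such that, for all $h'>0$,
$$
\begin{aligned}
D^-_{h'}\Lcal_gf(\beta_1)&\ge D_h^-f(\beta_0)-C(h/g+g+h'),\\
D^+_{h'}\Lcal_gf(\beta_1)&\le D_h^+f(\beta_0)+C(h/g+g+h').
\end{aligned}
$$
\end{lemma}
\begin{proof}
Call $y=\beta+z$ optimal for $\beta$ if $z$ is a minimizer. Consider the set of $\beta\in[\beta_0-C_1g,\beta_0+C_1g]$ that have an optimal point $y\le\beta_0$, and the set of those that have an optimal point $y\ge\beta_0$. Both are closed, they cover the interval, and by \eqref{small} both are non-empty. So some $\beta_1$ belongs to both.

Let $y=\beta_1+z\le\beta_0$ be optimal for $\beta_1$, and put $p=-2z/g$. For all $y'$ we have
\begin{equation}\label{touch}
-\frac{(y'-y)^2}g\le f(y')-f(y)-p(y'-y)\le C_0(y'-y)^2 .
\end{equation}
The first inequality expresses optimality. Together with semiconcavity it forces $f'(y)=p$, and the second one follows.

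If $y\ge\beta_0-h$, we use the first inequality at $y'=\beta_0-h$ and the second at $y'=\beta_0$. This gives $D_h^-f(\beta_0)\le p+h/g+C_0h$. If $y<\beta_0-h$, semiconcavity gives $D^-_hf(\beta_0)\le p+2C_0(\beta_0-y)\le p+Cg$. Finally, using the same $z$ at $\beta_1-h'$, we obtain from \eqref{touch}
$$
\Lcal_gf(\beta_1-h')\le f(y-h')+z^2/g\le\Lcal_gf(\beta_1)-ph'+C_0h'^2 .
$$
Thus $D^-_{h'}\Lcal_gf(\beta_1)\ge p-C_0h'$, which proves the first claim. The second follows in the same way from an optimal point $y\ge\beta_0$.
\end{proof}

\begin{theorem}\label{thm-persist}
Let $f_\sigma\in\mathcal C$ for $0\le\sigma\le1/C_0$, and assume that $f_\sigma\to f_0$ locally uniformly as $\sigma\to0$. Assume also that for every $\sigma>0$ there is $g_\sigma\in[\sigma/C_0,C_0\sigma]$ with
\begin{equation}\label{onestep}
|f_{\sigma/2}(\beta)-\Lcal_{g_\sigma}f_\sigma(\beta)|\le C_0\sigma^{4/3}\qquad\text{for }|\beta|\le M+1 .
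\end{equation}
Let $0<\sigma\le1/C$, $h=\sigma^{7/6}$ and $|\beta_0|\le M$. Then there is $\beta_*$ with $|\beta_*-\beta_0|\le C\sigma$ and
$$
\partial^-f_0(\beta_*)\ge D_h^-f_\sigma(\beta_0)-C\sigma^{1/6},\qquad
\partial^+f_0(\beta_*)\le D_h^+f_\sigma(\beta_0)+C\sigma^{1/6}.
$$
\end{theorem}
\begin{proof}
Put $\sigma_n=2^{-n}\sigma$ and $h_n=\sigma_n^{7/6}$. Given $\beta_n$, let $\beta_{n+1}$ be the point provided by Lemma \ref{lem-sharp} for $f_{\sigma_n}$, $g_{\sigma_n}$ and $h_n$. Then $|\beta_{n+1}-\beta_n|\le C\sigma_n$. For small $\sigma$ the sequence therefore stays in the allowed range and converges to some $\beta_*$ within $C\sigma$ of $\beta_0$. By the lemma and \eqref{onestep},
$$
D^-_{h_{n+1}}f_{\sigma_{n+1}}(\beta_{n+1})\ge D^-_{h_n}f_{\sigma_n}(\beta_n)-C\Big(\frac{h_n}{\sigma_n}+\sigma_n+\frac{\sigma_n^{4/3}}{h_{n+1}}\Big).
$$
The loss is at most $C\sigma_n^{1/6}$, and its sum over $n$ is at most $C\sigma^{1/6}$. For fixed $h'>0$ and $h_n\le h'$, semiconcavity now gives
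$$
D^-_{h'}f_{\sigma_n}(\beta_n)\ge D^-_{h_n}f_{\sigma_n}(\beta_n)-C_0h'\ge D^-_hf_\sigma(\beta_0)-C\sigma^{1/6}-C_0h' .
$$
We let $n\to\infty$ and then $h'\to0$. The right derivative is treated in the same way.
\end{proof}

\section{The effect of one shell of momenta}\label{sec-shell}

We will use four standard facts.

First, if $c=\int f(k)a(k)\,\d k$ with $f$ supported in a set $S$, and $H_f^S$ is the part of $H_f$ with momenta in $S$, then the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
c^*c\le\Big(\int\frac{|f|^2}\omega\,\d k\Big)H_f^S .
\end{equation}

Second, let $V^\theta=V+\theta|V|$. For vectors $u(y)$ and $v(y)$ in a Hilbert space and $0<\theta\le1$,
\begin{equation}\label{split}
\int V^{-\theta}\|u\|^2-\frac2\theta\int|V|\,\|v\|^2\le\int V\|u+v\|^2\le\int V^\theta\|u\|^2+\frac2\theta\int|V|\,\|v\|^2 .
\end{equation}
A superscript $\theta$ on any quantity will mean that $V$ is replaced by $V^\theta$.

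Third, we have \emph{localization}: for $\ell\ge1$, restricting to states supported in $|x|\le\ell$ raises the infimum of \eqref{ham} by at most $C\kappa\ell^{-2}$. Indeed, let $\chi\geq0$ be supported in this ball, with $\int\chi^2=1$ and $K(\chi)\le C\ell^{-2}$. For normalized $\Psi$ the IMS formula gives $\int K(\chi(\cdot-z)\Psi)\,\d z\le K(\Psi)+K(\chi)$. The other terms of \eqref{ham} commute with $\chi$, and \eqref{ham} is translation invariant.

Fourth, we use \emph{coherent states}. Let $p(c^*,c)$ be a normal ordered polynomial of degree two in finitely many annihilation operators $c$ and their adjoints. Its coefficients may act on the remaining variables. If $\Pi(\d z)$ is the resolution of the identity into coherent states of these modes, then
\begin{equation}\label{coherent}
p(c^*,c)=\int p(\bar z,z)\,\Pi(\d z)-t,
\end{equation}
where $t$ is the trace of the quadratic part of $p$. For example, $c^*c$ contributes $[c,c^*]$ to $t$.

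Let $Q_s(\psi)$ and $\Ecal_s(\lambda)$ be defined as in \eqref{pekar}, with the constraint that $\widehat\phi(k)=0$ for $|k|\le s$. In the next lemma $C$ depends only on $A$.

\begin{lemma}\label{lem-apriori}
The energy $E_s^\theta(b)$ depends only on $|b|$, and $E^\theta_s(b)-b^2\int V^\theta$ is concave in $b\in\R$. For $|\theta|\le\tau/4$ and $0\le s\le\tau/C$,
$$
|E_s^\theta(b)|\le\frac C\tau|b|^2,\qquad|E^\theta_s(b)-E_s(b)|\le\frac{C|\theta|}{\tau^2}|b|^2,\qquad0\le E_s(b)-E_0(b)\le\frac{Cs}{\tau^2}|b|^2 .
$$
The same three bounds, with $|b|=1$, hold for $Q^\theta_s(\psi)$ uniformly in $\psi$.
\end{lemma}
\begin{proof}
The phase of $b$ can be absorbed into $a$. After subtracting $b^2\int V^\theta$, the form is affine in $b\in\R$, so its infimum is concave.

For $|\theta|\le\tau/2$ the potential $V^\theta$ is stable with margin $\tau/2$. We use
$$
\|(a_y^s+b)\Psi(x)\|^2\le(1+\tau/2)\|a^s_y\Psi(x)\|^2+(1+2/\tau)|b|^2\|\Psi(x)\|^2
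$$
and apply \eqref{stable} to $y\mapsto a_y^s\Psi(x)$, whose Dirichlet form is $\langle\Psi(x),H_f\Psi(x)\rangle$. This yields $E_s^\theta(b)\ge-C|b|^2/\tau$. The vacuum with a widely spread particle gives $E^\theta_s(b)\le|b|^2\int V^\theta$. So the first bound holds for $|\theta|\le\tau/2$. The second follows because $E_s^\theta$ is concave in $\theta$.

Putting the modes $|k|\le s$ into their vacuum shows that $E_0\le E_s$. Conversely, by \eqref{CS} the part $c_y=a^0_y-a^s_y$ satisfies $c_y^*c_y\le CsH_f^{\{|k|\le s\}}$. Apply \eqref{split} with $v=c_y\Psi$ and with $\theta$ a large multiple of $s$. The error term is absorbed by $H_f^{\{|k|\le s\}}$, so $E_0\ge E_s^{-\theta}$. This proves the third bound. For $Q_s$ one repeats these steps with a function $\phi$ in place of $a$.
\end{proof}

We now measure momenta in units of $\tau$ and amplitudes in units of $\sqrt{\kappa\tau}$:
\begin{equation}\label{rescale}
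f_\sigma(\beta)=\frac1\kappa E_{\tau\sigma}\big(\sqrt{\kappa\tau}\,\beta\big),\qquad g_\sigma=\frac1\tau\int_{\tau\sigma/2<|k|\le\tau\sigma}\frac{\d k}{\omega(k)} .
\end{equation}
In three dimensions $g_\sigma$ is of order $\sigma$. By Lemma \ref{lem-FK},
\begin{equation}\label{f0}
f_0(\beta)=\kappa^{-1}E(\kappa,\kappa\tau\beta^2).
\end{equation}

\begin{theorem}\label{thm-shell}
Let $\kappa\ge\kappa_1>0$ and $M\geq1$. The functions \eqref{rescale} satisfy the assumptions of Theorem \ref{thm-persist}, with a constant $C_0$ that depends only on $A$, $\kappa_1$ and $M$.
\end{theorem}
\begin{proof}
Lemma \ref{lem-apriori} shows that $f_\sigma^\theta\in\mathcal C$ for $|\theta|\le\tau/4$, and that
\begin{equation}\label{fbounds}
|f^\theta_\sigma(\beta)-f_\sigma(\beta)|\le C\frac{|\theta|}\tau\beta^2,\qquad|f_\sigma(\beta)-f_0(\beta)|\le C\sigma\beta^2 .
\end{equation}
It remains to prove \eqref{onestep} for small $\sigma$. By symmetry we may take $\beta\ge0$. We set
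$$
s=\tau\sigma,\qquad b=\sqrt{\kappa\tau}\,\beta,\qquad g=g_\sigma,\qquad\ell=\sigma^{-2/3},\qquad\theta=\tau\sigma^{4/3}.
$$
Let $S=\{s/2<|k|\le s\}$, and let $c_y=a^{s/2}_y-a^s_y$ be the field of this shell. Localization to $|x|\le\ell$ costs at most $C\kappa\sigma^{4/3}$. After it, only points $|y|\le\ell+A$ enter the interaction.

\emph{Upper bound.} Let $z$ be a minimizer for $\Lcal_gf_\sigma(\beta)$, so that $|z|\le C\sigma$, and put $\zeta=\sqrt{\kappa\tau}\,z$. In the shell we take the coherent state with amplitude $\zeta/(\tau g\,\omega(k))$. Its field energy is $\kappa z^2/g$. It is an eigenvector of $c_y$ with eigenvalue $\zeta u(y)$, where $|u(y)-1|\le s|y|$. For the other variables we take a localized approximate ground state of $H^\theta_s(b+\zeta)$. By \eqref{split},
$$
E_{s/2}(b)\le E_s^\theta(b+\zeta)+\kappa z^2/g+C\theta^{-1}\zeta^2s^2\ell^2+C\kappa\sigma^{4/3}.
$$
The third term is at most $C\kappa\sigma^{4/3}$. With \eqref{fbounds} we get $f_{\sigma/2}(\beta)\le\Lcal_gf_\sigma(\beta)+C\sigma^{4/3}$.

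\emph{Lower bound.} For $|y|\le\ell+A$, \eqref{CS} gives
$$
(c_y-c_0)^*(c_y-c_0)\le C\ell^2s^3H_f^S,\qquad c_0^*c_0\le\tau g\,H_f^S .
$$
Apply \eqref{split} with $v=(c_y-c_0)\Psi$. The error term is at most $\eps H_f^S$, where $\eps=C\sigma^{1/3}$ is an upper bound for $C\ell^2s^3/\theta$. Thus, on localized states,
$$
H_{s/2}(b)\ge-\kappa\Delta_x+H_f^{\{|k|>s\}}+\int V^{-\theta}(y-x)(a_y^s+b+c_0)^*(a_y^s+b+c_0)\,\d y+\frac{1-\eps}{\tau g}\,c_0^*c_0 .
$$
The right side involves only one mode of the shell, and $[c_0,c_0^*]\le Cs^3$. In \eqref{coherent} we therefore have $t\le Cs^3(1+1/(\tau g))\le C\sigma^2$. Hence
$$
E_{s/2}(b)\ge\inf_{\zeta\in\mathbb C}\Big\{E_s^{-\theta}(b+\zeta)+\frac{1-\eps}{\tau g}|\zeta|^2\Big\}-C\sigma^2-C\kappa\sigma^{4/3}.
$$
Since $E_s^{-\theta}$ depends only on the modulus and $|\zeta|\ge\big||b+\zeta|-b\big|$, we may restrict to real $\zeta$. This gives
$$
f_{\sigma/2}(\beta)\ge\inf_{z\in\R}\Big\{f_\sigma^{-\theta}(\beta+z)+(1-\eps)\frac{z^2}g\Big\}-C\sigma^{4/3}.
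$$
By \eqref{small} the infimum is attained at some $|z|\le C\sigma$. Removing $\eps$ then costs $C\eps\sigma\le C\sigma^{4/3}$, and removing $\theta$ costs $C\sigma^{4/3}$ by \eqref{fbounds}.
\end{proof}

\section{Proofs of the main results}\label{sec-proofs}

To obtain a corner of $E$, it is now enough to find an approximate corner of a single function $f_\sigma$. The statements about $N_T$ will follow from the next lemma.

\begin{lemma}\label{lem-rate}
Consider a sequence of models on $\Z^3$ with parameters $(V,\kappa,\nu)$. Suppose that, for every small fixed $u\in\R$, we have along the sequence
\begin{equation}\label{homog}
\limsup\,\kappa^{-1}\big|E(\e^u\kappa,(1+u)\nu)-(1+u)E(\kappa,\nu)\big|\le Cu^2 .
\end{equation}
Then for every $\delta>0$, in all models far enough along the sequence, it is typical that
\begin{equation}\label{rate}
\Big|\frac{N_T}T-6\kappa+E(\kappa,\nu)-\nu\frac{\A_T}T\Big|\le\delta\kappa .
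\end{equation}
\end{lemma}
\begin{proof}
Replacing $\kappa$ by $\e^u\kappa$ multiplies $\P$ by $\exp\{uN_T-6\kappa(\e^u-1)T\}$. Therefore
$$
\lim_{T\to\infty}\frac1T\log\widehat\E_T\big[\e^{u(N_T-\nu\A_T)}\big]=6\kappa(\e^u-1)-E(\e^u\kappa,(1+u)\nu)+E(\kappa,\nu).
$$
By \eqref{homog} the right side equals $u(6\kappa-E(\kappa,\nu))+\kappa(O(u^2)+o(1))$. We apply the exponential Chebyshev inequality with $u$ a small positive or negative multiple of $\delta$.
\end{proof}

Note that \eqref{homog} holds whenever the rescaled energies converge locally uniformly to a locally Lipschitz function that is homogeneous of degree one in $(\kappa,\nu)$.

\subsection{Proof of Theorem \ref{thm1}.}
Here $V=\gamma\1_{\{0\}}$ with $\gamma=-(1-\tau)/G$.

\begin{lemma}\label{lem-threshold}
Fix $\sigma\ge0$. As $\tau\to0$, locally uniformly in $\kappa>0$ and $\beta$,
$$
f_\sigma(\beta)\to\min\Big\{0,\;6-\frac{\beta^2}{G+\sigma/(2\pi^2)}\Big\}.
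$$
\end{lemma}
\begin{proof}
Let $s=\tau\sigma$, $b=\sqrt{\kappa\tau}\,|\beta|$ and $a_x=a_x^s$. Let $G_s(x)$ be defined like $G(x)$, with the integral restricted to $|k|>s$, and put $G_s=G_s(0)$. We have $H_s(b)=-\kappa\Delta_x+W_x$, where
$$
W_x=H_f+\gamma(a_x+b)^*(a_x+b).
$$
Completing the square shows that the infimum of $W_x$ is $w=\gamma b^2/(1+\gamma G_s)$. Since $G-G_s=(1+o(1))s/(2\pi^2)$, we have $w/\kappa\to-\beta^2/(G+\sigma/(2\pi^2))$. A widely spread particle gives $E_s(b)\le0$, and a particle sitting at one site gives $E_s(b)\le6\kappa+w$. It remains to prove that
\begin{equation}\label{lower}
E_s(b)\ge\min\{0,6\kappa+w\}-o(1).
\end{equation}
The idea is that a large field at one site is incompatible with a large field at the next one, so a particle that carries a large field cannot hop.

For neighbours $x\sim y$ let $\rho=G_s(x-y)/G_s$. As $s\to0$ this converges to $1-1/(6G)\in(0,1)$. The functions $\e^{ikx}$ and $\e^{iky}-\rho\e^{ikx}$ are orthogonal with respect to $\omega^{-1}\1_{\{|k|>s\}}\d k$. With $B=a_y-\rho a_x$, Bessel's inequality gives
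$$
H_f\ge\frac{a_x^*a_x}{G_s}+\frac{B^*B}{(1-\rho^2)G_s},\qquad\text{hence}\qquad W_x\ge w+\frac{B^*B}{G}.
$$
The fields $\varphi_x=a_x+a_x^*$ commute with one another, and $\varphi_y-\rho\varphi_x=B+B^*$. Let $\Psi$ be normalized with energy at most $1$. Since $(B+B^*)^2\le4B^*B+C$, we obtain
\begin{equation}\label{neigh}
\sum_x\sum_{y\sim x}\|(\varphi_y-\rho\varphi_x)\Psi(x)\|^2\le C,
\end{equation}
with $C$ independent of $\tau$.

Choose smooth functions $\chi_1,\chi_2\geq0$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=1$ on $[-1,1]$ and $\chi_1=0$ outside $[-2,2]$. For $R\ge1$ put $\Psi_j(x)=\chi_j(\varphi_x/R)\Psi(x)$. Then
$$
\langle\Psi(x),\Psi(y)\rangle-\langle\Psi_1(x),\Psi_1(y)\rangle=\langle\Psi(x),F(\varphi_x,\varphi_y)\Psi(y)\rangle ,
$$
where $0\le F\le1$, and $F$ vanishes unless $\max(|\varphi_x|,|\varphi_y|)\ge R$. On that set, one of $|\varphi_y-\rho\varphi_x|$ and $|\varphi_x-\rho\varphi_y|$ is at least $(1-\rho)R$. By \eqref{neigh} and the Cauchy--Schwarz inequality, these differences sum over neighbours to at most $C/R$. Therefore
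\begin{equation}\label{hop}
K(\Psi)\ge K(\Psi_1)+6\|\Psi_2\|^2-C/R .
\end{equation}

The commutator of $a(k)$ with $\chi_j(\varphi_x/R)$ is $R^{-1}\e^{-ikx}\chi_j'(\varphi_x/R)$, and $\sum_j\chi_j\chi_j'=0$. This gives the IMS formula
$$
\langle\Psi,W\Psi\rangle\ge\langle\Psi_1,W\Psi_1\rangle+\langle\Psi_2,W\Psi_2\rangle-C/R^2 ,
$$
where $W$ acts as $W_x$ at the site $x$. For $\Psi_2$ we use $W_x\ge w$. For $\Psi_1$ we use $H_f+\gamma a_x^*a_x\ge0$, so that $W_x\ge\gamma b\varphi_x+\gamma b^2$, together with $|\varphi_x|\le2R$. Combining this with \eqref{hop} yields
$$
\langle\Psi,H_s(b)\Psi\rangle\ge(6\kappa+w)\|\Psi_2\|^2-C(Rb+b^2+1/R).
$$
Since $b\to0$, we obtain \eqref{lower} by letting first $\tau\to0$ and then $R\to\infty$.
\end{proof}

We can now prove the theorem. Fix $\kappa$ and a small $\sigma>0$. The limit in Lemma \ref{lem-threshold} has a corner at
$$
\beta_0=\sqrt{6(G+\sigma/(2\pi^2))},
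$$
with slope $0$ on the left and $-12/\beta_0$ on the right. With $h=\sigma^{7/6}$, for all sufficiently small $\tau$ we therefore have
$$
D_h^-f_\sigma(\beta_0)\ge-\sigma,\qquad D_h^+f_\sigma(\beta_0)\le-12/\beta_0+\sigma .
$$
The constants in Theorem \ref{thm-shell} do not depend on $\tau$. So Theorem \ref{thm-persist} gives a point $\beta_*=\sqrt{6G}+O(\sigma)$ at which the same two bounds hold for $\partial^\mp f_0$, up to $C\sigma^{1/6}$. Put $\nu_c=\kappa\tau\beta_*^2$. By \eqref{f0} we have $\nu\,\partial^\pm E=\frac12\kappa\beta\,\partial^\pm f_0$, so
\begin{equation}\label{slopes}
\nu_c\,\partial^-E(\kappa,\nu_c)\ge-C\kappa\sigma^{1/6},\qquad\nu_c\,\partial^+E(\kappa,\nu_c)\le-6\kappa+C\kappa\sigma^{1/6}.
\end{equation}
For small $\sigma$ this is a corner at the required location.

Lemma \ref{lem-threshold} with $\sigma=0$ says that $E(\kappa,\tau l)\to\min\{0,6\kappa-l/G\}$ locally uniformly. Hence \eqref{homog} holds as $\tau\to0$ with $\nu/\tau$ bounded. Moreover $|E(\kappa,\nu)|\le C\kappa\sigma$ near $\nu_c$ when $\tau$ is small. By concavity, the first bound in \eqref{slopes} extends to all supergradients on the left of $\nu_c$, and the second to those on the right. The statements about $N_T$ now follow from \eqref{typical} and \eqref{rate}, once $\sigma$ and then $\tau$ are small enough. \qed

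\subsection{Proof of Theorem \ref{thm2}.}
In this subsection $V$ and $\tau$ are fixed, and constants may depend on them.

\begin{lemma}\label{lem-classical}
For every fixed small $s\ge0$ and every $\lambda>0$, we have $\kappa^{-1}E_s(\sqrt{\kappa\lambda})\to\Ecal_s(\lambda)$ as $\kappa\to\infty$.
\end{lemma}
\begin{proof}
Let $b=\sqrt{\kappa\lambda}$. Products of $\psi$ and the coherent state with amplitude $b\phi$ show that $E_s(b)\le\kappa\Ecal_s(\lambda)$.

For the lower bound, fix $\ell\geq1$ and a small $\theta>0$, and localize to $|x|\le\ell$. Let $B$ be the ball of radius $\ell+A$. The operator
$$
(\mathcal Tf)(y)=\int_{|k|>s}\e^{iky}\omega(k)^{-1/2}f(k)\,\d k
$$
is compact from $L^2(\d k)$ to $L^2(B)$. It has finite rank on $\Z^3$, and on $\R^3$ this is Rellich's theorem. So there are orthonormal bounded functions $e_1,\dots,e_n$, compactly supported in $\{|k|>s\}$, such that the projection $P$ onto their span satisfies $2A\|\mathcal T(1-P)\|^2\le\theta$. Put $c_j=\int\bar e_j\,\omega^{1/2}a(k)\,\d k$. Then
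$$
\begin{aligned}
a^s_y\Psi&=\sum_j(\mathcal Te_j)(y)\,c_j\Psi+\big(\mathcal T(1-P)\omega^{1/2}a\Psi\big)(y),\\
\langle\Psi,H_f\Psi\rangle&=\sum_j\|c_j\Psi\|^2+\|(1-P)\omega^{1/2}a\Psi\|^2 .
\end{aligned}
$$
We apply \eqref{split} with $v$ equal to the last term of the first line. The error is absorbed by the last term of the second line. What remains is a polynomial in $c_1,\dots,c_n$ and their adjoints. In \eqref{coherent}, its trace $t$ is bounded uniformly in $\kappa$ and in $|x|\le\ell$. Its symbol is
$$
-\kappa\Delta_x+K(\phi)+\int V^{-\theta}(y-x)|b+\phi(y)|^2\,\d y,\qquad\phi=\sum_jz_j\mathcal Te_j ,
$$
which is at least $\kappa\Ecal_s^{-\theta}(\lambda)$. Thus
$$
\liminf_{\kappa\to\infty}\kappa^{-1}E_s(b)\ge\Ecal_s^{-\theta}(\lambda)-C\ell^{-2}.
$$
We let $\ell\to\infty$ and $\theta\to0$, using Lemma \ref{lem-apriori}.
\end{proof}

The case $s=0$ is the first assertion of the theorem. By concavity the convergence is locally uniform.

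Let $\lambda_*$ satisfy \eqref{separated}. Since $Q$ is bounded, there are $\eps>0$ and an arbitrarily small open interval $I\ni\lambda_*$ such that
$$
K(\psi)+\lambda Q(\psi)\ge\Ecal(\lambda)+\eps\qquad\text{if }\lambda\in I\text{ and }q_1\le Q(\psi)\le q_2 .
$$
By Lemma \ref{lem-apriori}, $Q\le Q_s\le Q+Cs$. So for small $s$, Lemma \ref{lem-jump} applies to $\Ecal_s$ on $I$, with the levels $q_1+Cs$ and $q_2$. It provides $\lambda_0\in I$ with
$$
\partial^-\Ecal_s(\lambda_0)\ge q_2,\qquad\partial^+\Ecal_s(\lambda_0)\le q_1+Cs .
$$

Fix such an $s=\tau\sigma$, and let $\beta_0=\sqrt{\lambda_0/\tau}$ and $h=\sigma^{7/6}$. By Lemma \ref{lem-classical}, $f_\sigma(\beta)$ converges to $\Ecal_s(\tau\beta^2)$, and this function belongs to $\mathcal C$. Hence, for all large $\kappa$,
$$
D_h^-f_\sigma(\beta_0)\ge2\tau\beta_0q_2-C\sigma,\qquad D_h^+f_\sigma(\beta_0)\le2\tau\beta_0q_1+C\sigma .
$$
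The constants in Theorem \ref{thm-shell} are uniform in $\kappa\ge1$. Theorem \ref{thm-persist} and \eqref{f0} therefore give $\nu_c=\kappa(\lambda_0+O(\sigma))$ with
$$
\partial^-E(\kappa,\nu_c)\ge q_2-C\sigma^{1/6},\qquad\partial^+E(\kappa,\nu_c)\le q_1+C\sigma^{1/6}.
$$
Taking $I$ and $\sigma$ small proves the second assertion.

Finally, $E(\kappa,\nu)=\kappa\Ecal(\nu/\kappa)+o(\kappa)$ and $\Ecal$ is Lipschitz, so \eqref{homog} holds. The statement about $N_T$ follows from \eqref{typical} and \eqref{rate}. \qed

\subsection{Proof of Corollary \ref{cor}.}
By Theorem \ref{thm2} it suffices to find separated corners of $\Ecal$.

\smallskip
\emph{Proof of {\rm(a)}.} We write $Q_\gamma$ and $\Ecal_\gamma$ to show the dependence on $\gamma$. For a finite non-empty set $D\subset\Z^3$ let
$$
\mu(D)=\min\{K(\psi):\psi=0\text{ outside }D\},\qquad\capa(D)=\inf\{K(\phi):\phi=-1\text{ on }D\},
$$
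and put
$$
\Ecal_\infty(\lambda)=\inf_D\{\mu(D)+\lambda\,\capa(D)\}.
$$
Clearly $\Ecal_\gamma\le\Ecal_\infty$. It is enough to consider connected $D$, because $\mu$ is attained on one component and the capacity is monotone. Sobolev's inequality gives $\capa(D)\ge c|D|^{1/3}$. So for $\lambda$ in a compact subset of $(0,\infty)$ only finitely many shapes compete, and $\Ecal_\infty$ is piecewise linear. Large cubes show that $\Ecal_\infty(\lambda)\to0$ as $\lambda\to0$, whereas $\mu(D)>0$ for every $D$. Hence $\Ecal_\infty$ has infinitely many corners.

We claim the following. Let $\gamma_j\to\infty$ and $\lambda_j\to\lambda>0$, and suppose that
$$
K(\psi_j)+\lambda_jQ_{\gamma_j}(\psi_j)\le\Ecal_{\gamma_j}(\lambda_j)+o(1).
$$
Then $\Ecal_{\gamma_j}(\lambda_j)\to\Ecal_\infty(\lambda)$, and every limit point of $Q_{\gamma_j}(\psi_j)$ is the capacity of a connected set that is optimal for $\Ecal_\infty(\lambda)$.

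To see this, let $\phi_j$ be optimal for $Q_{\gamma_j}(\psi_j)$ up to $o(1)$. Then
$$
K(\phi_j)+\gamma_j\sum_x\psi_j(x)^2|1+\phi_j(x)|^2\le C .
$$
By Sobolev's inequality, $S_j=\{|\phi_j|\ge\frac12\}$ has a bounded number of points. The mass of $\psi_j^2$ outside $S_j$ is at most $C/\gamma_j$. Let $B_j=\{x\in S_j:|\psi_j(x)|\ge\gamma_j^{-1/4}\}$. Then $\psi_j^2$ has mass $o(1)$ outside $B_j$, and $|1+\phi_j|\le C\gamma_j^{-1/4}$ on $B_j$. Since $\Delta$ is a bounded operator, it follows that
$$
K(\psi_j)\ge\mu(D_j)-o(1),\qquad Q_{\gamma_j}(\psi_j)\ge\capa(D_j)-o(1),
$$
where $D_j$ is a component of $B_j$ with $\mu(D_j)=\mu(B_j)$. In view of $\Ecal_{\gamma_j}\le\Ecal_\infty$, both inequalities are asymptotic equalities, and $D_j$ is asymptotically optimal. As there are only finitely many possible shapes, the claim follows.

Now take a corner of $\Ecal_\infty$. The capacities of the optimal connected sets at this point form a finite set, whose extreme values are the two one-sided derivatives. Choose $[q_1,q_2]$ strictly between two consecutive values. Let $I$ be an open interval around the corner, so small that no further shape is optimal on its closure. By the claim, Lemma \ref{lem-jump} applies to $\Ecal_\gamma$ on $I$ for all large $\gamma$. After shrinking $[q_1,q_2]$ slightly, we obtain a separated corner of $\Ecal_\gamma$ in $I$. We do this for $n$ corners of $\Ecal_\infty$, with disjoint intervals.

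\smallskip
\emph{Proof of {\rm(b)}.} Let $U=V*\psi^2$. Then $\int U=0$, so $Q\le0$, and $Q(\psi)<0$ whenever $U\neq0$, for instance if $\psi$ is Gaussian. By \eqref{stable}, $K(\phi)+\int U|\phi|^2\ge\tau K(\phi)$. Using $|\widehat V(k)|\le C|k|$ and the Gagliardo--Nirenberg inequality, we get
$$
|Q(\psi)|\le\frac1\tau\int\frac{|\widehat U(k)|^2}{|k|^2}\,\d k\le C\|\psi\|_4^4\le CK(\psi)^{3/2}.
$$
Since $Q$ is also bounded, $\lambda_*=\inf\{K(\psi)/|Q(\psi)|:Q(\psi)<0\}$ lies in $(0,\infty)$. We have $\Ecal=0$ on $[0,\lambda_*]$ and $\Ecal<0$ beyond.

The bound $K\ge c|Q|^{2/3}$ provides $q_0<0$ such that $K+\lambda Q\ge|Q|$ whenever $q_0\le Q\le0$ and $\lambda\le\lambda_*+1$. For $\lambda\in(\lambda_*,\lambda_*+1]$, minimizing sequences therefore eventually have $Q<q_0$. Thus $\partial^+\Ecal(\lambda_*)\le q_0$ and $\partial^-\Ecal(\lambda_*)=0$, and \eqref{separated} holds with $q_1=2q_0/3$ and $q_2=q_0/3$. \qed

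\subsection{Proof of Theorem \ref{thm3}.}
We show that $\widehat\P_T$ is a product measure up to bounded factors. That such a property implies differentiability is known from multifractal analysis \cite{H98}. We include a direct argument.

Split $[0,S+T]$ at time $S$, and let $\A'_T$ be the action of the second part of the path. For a boson that is at $y$ at time $S$, let $1-w^-(y)$ and $1-w^+(y)$ be the expectations of its Feynman--Kac weights on $[0,S]$ and on $[S,S+T]$. Since the counting measure is reversible for $Y$,
$$
\A_{S+T}=\sum_y\big[1-(1-w^-(y))(1-w^+(y))\big]=\A_S+\A_T'-\sum_yw^-(y)w^+(y).
$$
Let $p_t$ be the heat kernel of $Y$. From any starting point, the expected time that $Y$ spends on a given path is at most $\int_0^\infty p_t(0)\,\d t=G$. If $\gamma<0$, Khasminskii's lemma therefore bounds the expected weights by $(1+\gamma G)^{-1}$, and if $\gamma\ge0$ they are at most one. In both cases $|w^\pm(y)|\le C\int p_t(y-X_{S\pm t})\,\d t$. Hence
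$$
|\A_{S+T}-\A_S-\A_T'|\le C\int_0^\infty\!\!\int_0^\infty p_{s+t}(0)\,\d s\,\d t<\infty ,
$$
because $d\ge5$. It follows that, locally uniformly in $\nu$,
\begin{equation}\label{quasi}
C^{-1}\le Z_T\,\e^{TE(\kappa,\nu)}\le C,\qquad\widehat\P_{S+T}\ge C^{-1}\,\widehat\P_S\otimes\widehat\P_T ,
\end{equation}
where the measures are viewed as laws of increments.

Suppose that $q_1=\partial^+E(\kappa,\nu)<q_2=\partial^-E(\kappa,\nu)$. For fixed $m>0$, apply the first estimate in \eqref{quasi} at the densities $\nu$ and $\nu+m/T$. It shows that all limit points of
$$
\widehat\E_T\big[\e^{-m(\A_T/T-q_1)}\big]
$$
lie in $[C^{-1},C]$, with $C$ independent of $m$. Using this for $m$ and $2m$, the Cauchy--Schwarz inequality gives, for every $\delta>0$,
$$
C^{-1}\le\e^{-m\delta}+\Big(C\liminf_{T\to\infty}\widehat\P_T[\A_T/T\le q_1+\delta]\Big)^{1/2}.
$$
We let $m\to\infty$ and recall \eqref{typical}. The same reasoning applies to $q_2$. So there is $c>0$, independent of $\delta$, with
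$$
\liminf_{T\to\infty}\widehat\P_T\big[|\A_T/T-q_i|\le\delta\big]\ge c,\qquad i=1,2 .
$$

Now split $[0,T]$ at $rT$, where $0<r<1$. The second estimate in \eqref{quasi} yields
$$
\liminf_{T\to\infty}\widehat\P_T\big[|\A_T/T-rq_1-(1-r)q_2|\le2\delta\big]\ge c^2/C .
$$
For more than $C/c^2$ different values of $r$ and small $\delta$, these events are disjoint, and their probabilities add up to more than one. This contradiction shows that $E$ is differentiable in $\nu$. Being concave, it is continuously differentiable. \qed

\end{document}
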